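\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{theo}{Theorem}
\newtheorem{cor}{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\db}{\overline{\partial}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title{Holomorphic connections with monodromy in an arbitrary real form}
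\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Sigma$ be any compact Riemann surface of genus at least two, and let $G$ be a simply connected complex semisimple group. We prove that, for every noncompact real form $G_\R$, a Zariski general stable $G$-bundle on $\Sigma$ admits infinitely many holomorphic connections with monodromy in $G_\R$. For general bundles, this extends the existence theorem of Narasimhan--Seshadri and Ramanathan from the compact form to all real forms. In particular, a general vector bundle of degree zero carries flat Hermitian metrics of every signature. For Hermitian groups of tube type we realize every Toledo invariant, including the maximal one, for which the monodromy is discrete and faithful.
\end{abstract}
\maketitle

\tableofcontents

\section*{Introduction}

Throughout, $\Sigma$ is a compact connected Riemann surface of genus $g\geq2$ and $G$ is a simply connected complex semisimple Lie group. A homomorphism $\pi_1(\Sigma)\to G$ defines a holomorphic principal $G$-bundle with a holomorphic connection. The construction is transcendental, and it is hard to see on the bundle any restriction imposed on the homomorphism. A basic restriction is to take values in a real form $G_\R\subset G$. The space of such representations has real dimension $(2g-2)\dim G$, and so does the moduli space of $G$-bundles. For the compact real form, Narasimhan and Seshadri \cite{NS} and Ramanathan \cite{Ra} proved that every stable bundle comes from exactly one of these representations, up to conjugation.

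The first noncompact case is $G_\R=\SL(2,\R)$. Katz \cite[pp.~555--556]{Ka} records the question of Bers of determining the rank two bundles on a given $\Sigma$ that come from Fuchsian representations. It is listed as open in the survey \cite{BDHHS}. For the unstable bundles underlying projective structures, real monodromy was studied by Faltings \cite{Fa}, and Fuchsian monodromy is described by grafting \cite{Go2}. Irreducible $\SL(2,\R)$-connections on the trivial bundle were constructed in \cite{BDH}. Biswas, Dumitrescu, Heller and Heller \cite{BDHH} then found, in each genus, a hyperelliptic surface on which the trivial bundle has infinitely many Fuchsian connections. Their proof also covers a real one-parameter family of symmetric bundles on that surface. After further work in \cite{BDHH2}, Lin and Markovi\'c \cite{LM} realized every discrete faithful $\SL(2,\C)$-representation on the trivial bundle over some Riemann surface.

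These results concern rank two, and either special bundles or a complex structure which is allowed to move. Here we fix an arbitrary surface and treat all groups and all real forms.

\begin{theo}[Main Theorem]\label{main}
Let $G_\R$ be a noncompact real form of $G$. There is a dense Zariski open subset $\mathcal U$ of the moduli space of stable $G$-bundles on $\Sigma$ such that every $E\in\mathcal U$ admits infinitely many holomorphic connections with monodromy in $G_\R$, whose monodromy representations are pairwise nonconjugate.
\end{theo}

Thus the existence part of the Narasimhan--Seshadri theorem holds generically for every real form, while uniqueness fails for all the noncompact ones. The real form need not be split or quasi-split. This is significant because abelianization, the tool used in \cite{BDHH}, does not describe the other real forms: their spectral data involve bundles of higher rank, see \cite{HS}.

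A nondegenerate Hermitian form on a holomorphic vector bundle has a Chern connection, whether or not it is definite. We call the form flat if this connection is flat. Taking $G_\R=\SU(p,q)$ gives

\begin{cor}\label{cor1}
Let $p,q\geq1$. A Zariski general stable vector bundle of rank $p+q$ and degree zero on $\Sigma$ carries infinitely many pairwise nonproportional flat Hermitian forms of signature $(p,q)$.
\end{cor}

Bers' question also prescribes a connected component of the space of representations. The components of Fuchsian type for a simple Hermitian group are those on which the Toledo invariant $T$ is extremal. If the real rank is $r$, we normalize $T$ so that the Milnor--Wood inequality reads $|T|\leq r(g-1)$. Representations with $|T|=r(g-1)$ are called maximal; they are discrete and faithful \cite{BIW}. The groups of tube type are, up to isogeny, $\mathrm{Sp}(2n,\R)$, $\SU(n,n)$, $\mathrm{SO}^*(4n)$, $\mathrm{SO}_0(2,n)$ and $E_{7(-25)}$.

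\begin{theo}\label{toledo}
Let $G_\R$ be simple, Hermitian of tube type and of real rank $r$. For every $E\in\mathcal U$ and every integer $T$ with $|T|\leq r(g-1)$, infinitely many of the connections in Theorem \ref{main} can be chosen to have Toledo invariant $T$. In particular, $E$ comes from infinitely many maximal representations.
\end{theo}

For $\SL(2,\R)$ the maximal representations are the Fuchsian ones \cite{Go3}. Theorem \ref{toledo} therefore answers Bers' question, and its higher rank analogue, for the general bundle on every Riemann surface.

We do not determine the complement of $\mathcal U$. In particular, we do not prove that every stable bundle has a $G_\R$-connection, and the theorems say nothing about the trivial bundle.

\section*{Strategy}

Let $\fa$ be a maximal split abelian subalgebra of the Lie algebra of $G_\R$, and let $L\subset G$ be its centralizer. The real form $L_\R$ is compact modulo its center, so Ramanathan's theorem provides flat $L_\R$-connections on stable $L$-bundles. We transfer these connections to $G$-bundles.

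Fix a holomorphic $1$-form $\lambda$ with values in $\fa\otimes\C$. Its turning points are the zeros of the forms $\alpha(\lambda)$, where $\alpha$ is a restricted root. Proposition \ref{dominance} shows that a general $G$-bundle is a Hecke modification of a stable $L$-bundle at these points. Away from them we add $R\lambda$, with $R$ large, to the connection on the $L$-bundle. Near a turning point we use a rescaled parabolic cylinder equation with real Stokes factors. As $R\to\infty$, this local model turns into a Hecke modification.

The difficulty is that the parameters of the modification are complex, while those of the model must be real. We obtain the missing directions from small real deformations of the model which the rescaling magnifies. A change of order $1/\log R$ in the exponent of formal monodromy produces a complex gluing parameter of order one. When $2\alpha$ is also a root, a second deformation, of order $R^{-1/2}$, is needed. Proposition \ref{model} provides both. The resulting connection is almost flat (Proposition \ref{approx}). We correct it to a flat one, which changes the holomorphic structure slightly, and return to the prescribed bundle by Brouwer's fixed point theorem.

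Looking for real monodromy at large values of a Higgs field is the approach of \cite{BDHH} and of Mochizuki's appendix to it. Gluing local models at turning points is the method of \cite{MSWW} for Hitchin's equations, and Na \cite{Na} lets the parabolic weights vary with the scale in the case of $\SU(1,2)$. Parabolic cylinder models, with their logarithmic phases, are familiar from \cite{DZ}. Parametrizing bundles by Hecke modifications goes back to Tyurin \cite{Ty}.

\section{Preliminaries: Real forms and flat metrics}

\subsection{Metrics}\label{metrics}
Write $G_\R=G^\sigma$, where $\sigma$ is an antiholomorphic involution, and let $\fg_\R\subset\fg$ be the Lie algebras. Norms are taken in a fixed faithful representation of $G$.

A \emph{$G_\R$-metric} $H$ on a holomorphic $G$-bundle $E$ is a smooth reduction of the structure group to $G_\R$. It defines an antilinear involution $s_H$ of $\ad E$. A $\fg_\R$-valued $1$-form is determined by its $(0,1)$-part, which is arbitrary. Hence the reduction has a unique connection inducing the holomorphic structure of $E$, the Chern connection. Its curvature is denoted by $F_H$. If $F_H=0$, we call $H$ \emph{flat}; its Chern connection is then a holomorphic connection with monodromy in $G_\R$.

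In a holomorphic trivialization, $H$ is a map to $G/G_\R$, and $F_H$ is a smooth function of the $2$-jet of this map. If $H=\Psi G_\R$, then $s_H=\Ad(\Psi)\circ\sigma\circ\Ad(\Psi)^{-1}$. If moreover $\Psi$ is holomorphic, then $H$ is flat and $\Psi$ is a parallel frame. We use the same terminology for reductive groups.

\subsection{Restricted roots}\label{roots}
We refer to \cite[Chapter VI]{Kn}. Let $\theta$ be a Cartan involution of $\fg_\R$, and let $\fa\neq0$ be a maximal abelian subspace of its $(-1)$-eigenspace. The centralizer $L\subset G$ of $\fa$ is connected and reductive. Its real form $L_\R=L^\sigma$ has Lie algebra $\fl_\R=\fm\oplus\fa$, where $\fm$ is the Lie algebra of a compact connected group $M$. The torus $A_\C=\exp(\fa\otimes\C)$ is central in $L$. We have $L=M_\C A_\C$, and $M\exp(i\fa)$ is a maximal compact subgroup of $L$.

Let $\fg_\alpha\subset\fg$ be the weight spaces of $\fa$, and let $\Delta$ be the set of restricted roots $\alpha$ for which $\alpha/2$ is not a root. For $\alpha\in\Delta$ put $\fn_\alpha=\fg_\alpha\oplus\fg_{2\alpha}$ and $N_\alpha=\exp\fn_\alpha$. Then
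\[
\fg=\fl\oplus\bigoplus_{\alpha\in\Delta}\fn_\alpha .
\]
The centralizer $G^\alpha$ of $\ker\alpha\subset\fa$ has Lie algebra $\fg^\alpha=\fn_{-\alpha}\oplus\fl\oplus\fn_\alpha$.

Choose an $\mathfrak{sl}_2$-triple $(e_\alpha,h_\alpha,f_\alpha)$ in $\fg_\R$ with $e_\alpha\in\fg_\alpha$ and $f_\alpha=-\theta e_\alpha$. Then $h_\alpha\in\fa$ is the coroot, so $\alpha(h_\alpha)=2$ and $h_{-\alpha}=-h_\alpha$. The centralizer $\fz_\alpha\subset\fl_\R$ of the triple is $\theta$-stable, and equals $(\fz_\alpha\cap\fm)\oplus\ker\alpha$. Let $\fz_\alpha^\perp$ be its orthogonal complement in $\fl_\R$ for the Killing form. Decomposing $\fg^\alpha$ under the triple gives
\begin{equation}\label{sl2}
[\fl,e_\alpha]=\fg_\alpha,\qquad [e_\alpha,\fg_\alpha]=\fg_{2\alpha},\qquad
[e_\alpha,\fg_{-\alpha}]=[f_\alpha,\fg_\alpha]=\fz_\alpha^\perp\otimes\C .
\end{equation}
In particular, the $L$-orbit of $e_\alpha$ is Zariski open in $\fg_\alpha$. It contains all nonzero multiples of $e_\alpha$. We call an element of $\fn_\alpha$ \emph{generic} if its $\fg_\alpha$-component lies in this orbit.

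\subsection{Families of bundles}\label{families}
Our families of bundles are given by transition functions for a fixed finite cover of $\Sigma$. Continuity and convergence refer to locally uniform convergence of these functions. Two bundles with nearby transition functions are related by a smooth isomorphism which is $C^\infty$-close to the identity on a slightly smaller cover, and which depends continuously on them. We may therefore regard such families as families of Dolbeault operators on a single smooth bundle.

Let $E$ be a stable $G$-bundle, with Dolbeault operator $\db_0$. Its automorphism group is finite \cite{Ra}, so $H^0(\ad E)=0$. Represent $H^1(\ad E)$ by harmonic forms, and let $E_\tau$ be the bundle defined by $\db_\tau=\db_0+\tau$. The map $(u,\tau)\mapsto\exp(u)\cdot\db_\tau$, from $W^{1,4}$-sections times $H^1(\ad E)$ to operators of class $L^4$, is a local diffeomorphism at the origin. Its inverse gives a smooth map $\Pi$, defined on an $L^4$-neighborhood of $\db_0$, such that
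\begin{equation}\label{kuranishi}
\Pi(\db_\tau)=\tau,\qquad \db\cong\db_{\Pi(\db)} .
\end{equation}
The isomorphism is a gauge transformation close to the identity in $W^{1,4}$. Below, $\BB\subset H^1(\ad E)$ is a closed ball centered at $0$. It will be shrunk finitely many times, independently of the large parameter $R$.

\section{A local model with real Stokes factors}\label{local}

Fix $\alpha\in\Delta$ and write $e,h,f,\fz$ without the subscript. Let $\fg_j$, for $j=0,\pm2,\pm4$, be the eigenspaces of $\ad h$ in $\fg^\alpha$. Put $\fq=\fn_\alpha\oplus\fn_{-\alpha}$, and denote the components of $B\in\fq$ by $B_j\in\fg_j$. We consider the equation
\begin{equation}\label{ode}
\Psi'(w)=(wh+B)\Psi(w),\qquad \Psi\colon\C\longrightarrow G^\alpha .
\end{equation}

\subsection{Stokes factors}
Put
\begin{equation}\label{Lambda}
\Lambda=\Lambda(B)=\tfrac12[B_2,B_{-2}]+\tfrac14[B_4,B_{-4}]\in\fl .
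\end{equation}
For $j\in\Z$, let $V_j$ be the sector $(2j-1)\frac\pi4<\arg w<(2j+3)\frac\pi4$ in the universal cover of $\C^*$. The following lemma is classical; compare \cite{Wa,Bo}. Since $h$ need not be regular, we include a proof in the Appendix.

\begin{lemma}\label{sectorial}
Let $B$ vary in a small neighborhood of a point at which $\Lambda$ is central in $\fl$.
\begin{enumerate}
\item There is a unique series $\widehat F=\exp(\sum_{n\geq1}c_nw^{-n})$, with $c_n\in\fg^\alpha$, such that $\widehat Fw^\Lambda e^{w^2h/2}$ solves \eqref{ode} formally. The $c_n$ are holomorphic in $B$, and $[h,c_1]=-B$.
\item There is a unique solution $\Psi_j=F_jw^\Lambda e^{w^2h/2}$ with $F_j$ asymptotic to $\widehat F$ in $V_j$. It is holomorphic in $B$. The expansion is uniform on closed subsectors, locally uniformly in $B$.
\item We have $\Psi_j=\Psi_{j-1}S_j$, where $S_j\in N_\alpha$ for odd $j$ and $S_j\in N_{-\alpha}$ for even $j$. Moreover,
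\begin{equation}\label{relation}
S_1S_2S_3S_4=e^{2\pi i\Lambda}.
\end{equation}
\end{enumerate}
\end{lemma}

By uniqueness, all these objects are equivariant under conjugation by $L$.

For $B=e-f$, they come from the homomorphism $\SL(2,\C)\to G^\alpha$ defined by the triple, and $\Lambda=-h/2$. Write $S_1=\exp(ae)$ and $S_2=\exp(bf)$. The upper left entry of the identity $S_1S_2=-S_4^{-1}S_3^{-1}$ in $\SL(2,\C)$ gives $ab=-2$. Replacing $B$ by its conjugate $\kappa e-\kappa^{-1}f$ replaces $(a,b)$ by $(\kappa a,\kappa^{-1}b)$. Fix $\kappa\in\C^*$ which makes both numbers real, and put
\[
e^0=\kappa e,\qquad f^0=\kappa^{-1}f,\qquad B^0=e^0-f^0 .
\]
For $B$ near $B^0$, define $\mu=\mu(B)\in\fl$ by
\[
\Lambda=-\tfrac12h+i\mu .
\]
Let $\mathcal R$ be the set of $B$ near $B^0$ for which $S_1$ and $S_2$ belong to $G_\R$.

\begin{lemma}\label{reallocus}
The map $B\mapsto(S_1,S_2)\in N_\alpha\times N_{-\alpha}$ is biholomorphic near $B^0$. Hence $\mathcal R$ is a submanifold, and $T_{B^0}\mathcal R$ is a real form of $\fq$. For $B\in\mathcal R$, all the $S_j$ lie in $G_\R$, and $\mu\in\fl_\R$.
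\end{lemma}

\begin{proof}
Multiplication $L\times N_{-\alpha}\times N_\alpha\to G$ is injective and commutes with $\sigma$. By \eqref{relation}, the pair $(S_1,S_2)$ therefore determines $S_3$, $S_4$ and $e^{2\pi i\Lambda}$, and these are real if $S_1$ and $S_2$ are. We have $e^{2\pi i\Lambda}=e^{-\pi ih}e^{-2\pi\mu}$, where $e^{-\pi ih}$ is real and $\mu$ is small. So $\mu$ is determined too, and it is real on $\mathcal R$. The remaining factors satisfy $S_{j+4}=e^{-2\pi i\Lambda}S_je^{2\pi i\Lambda}$.

Suppose that $B$ and $\widetilde B$ have the same image. Then $\widetilde\Psi_j\Psi_j^{-1}=\widetilde F_jF_j^{-1}$ is entire, independent of $j$, and tends to $1$ at infinity. Thus $B=\widetilde B$. An injective holomorphic map between manifolds of the same dimension is biholomorphic onto its image.
\end{proof}

\subsection{Real deformations of the model}

\begin{proposition}\label{model}
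There is a smooth map $(x,y)\mapsto B(x,y)\in\mathcal R$, defined near the origin of $\fz^\perp\times\fg_4$, such that
\[
B(0,0)=B^0,\qquad B_4(x,y)=y,\qquad \mu(B(x,y))=x+O(|x|^2+|y|^2).
\]
\end{proposition}

Note that $x$ ranges over a real vector space, and $y$ over a complex one.

\begin{proof}
Put $\mathcal T=T_{B^0}\mathcal R$, $\fq^+=\fg_2\oplus\fg_{-2}$ and $\fq^-=\fg_4\oplus\fg_{-4}$. We use two symmetries of \eqref{ode}.

\emph{The half turn.} Let $\iota$ be the involution of $\fq$ equal to $\pm1$ on $\fq^\pm$, and let $u=e^{\pi ih/2}$. Then $\iota B=-\Ad(u)B$. The function
\[
u\,\Psi_{j+2}(e^{\pi i}w)\,e^{\pi\mu}=uF_{j+2}(e^{\pi i}w)u^{-1}\,w^\Lambda e^{w^2h/2}
\]
is the $j$-th sectorial solution for $\iota B$. Hence $S_j(\iota B)=e^{-\pi\mu}S_{j+2}(B)e^{\pi\mu}$, and $\iota$ preserves $\mathcal R$. It follows that $\mathcal T=\mathcal T^+\oplus\mathcal T^-$, where $\mathcal T^\pm$ is a real form of $\fq^\pm$.

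\emph{The quarter turn.} We claim that
\begin{equation}\label{transverse}
\mathcal T\cap\fg_{-4}=0 .
\end{equation}
Let $v\in\fg_{-4}$ and $B^t=B^0+tv$, so that $\Lambda(B^t)=-h/2$. Since $[f^0,v]=0$, the gauge transformation $\exp(wf^0)$ changes the coefficient $wh+B^t$ into
\[
e^0+w^2f^0+tv .
\]
Substituting $iw$ for $w$ and conjugating by $e^{-\pi ih/4}$ gives the same equation with $-it$ in place of $t$. Thus, if
\[
\Gamma(w)=\exp(-wf^0)\,e^{-\pi ih/4}\exp(iwf^0),
\]
then $\Psi(w)\mapsto\Gamma(w)\Psi(iw)$ sends solutions for $B^t$ to solutions for $B^{-it}$.

Let $\omega$ be a Weyl element of our $\SL(2,\C)$, so that $\Ad(\omega)h=-h$. In $V_j$ we have
\[
\Gamma(w)\Psi_{j+1}(iw)\,\omega=K_j(w)\,w^{-h/2}e^{w^2h/2},\qquad
K_j=\Gamma(w)F_{j+1}(iw)\,\omega\, e^{\pi ih/4}w^h .
\]
The $K_j$ are asymptotic to a formal Laurent series $\widehat K$ which does not depend on $j$. If $\widehat F$ is the series for $B^{-it}$, then $Z=\widehat F^{-1}\widehat K$ satisfies $Z'=(w-\frac1{2w})[h,Z]$. A Laurent series solving this equation commutes with $h$ and is constant, so $Z\in L$. By uniqueness in Lemma \ref{sectorial}(2),
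\[
\Gamma(w)\,\Psi_{j+1}^{B^t}(iw)=\Psi_j^{B^{-it}}(w)\,C(t),
\]
where $C(t)\in L\omega^{-1}$ is holomorphic in $t$ and independent of $j$. Consequently,
\begin{equation}\label{rotation}
S_j(B^{-it})=C(t)\,S_{j+1}(B^t)\,C(t)^{-1}.
\end{equation}

The element $C(0)$ comes from $\SL(2,\C)$, and the Stokes factors of $B^0$ are real. Hence $\sigma(C(0))^{-1}C(0)$ commutes with the nontrivial opposite unipotents $S_2(B^0)$ and $S_3(B^0)$. It therefore comes from $\pm1$, which acts trivially on $\fg^\alpha$. So conjugation by $C(0)$ commutes with $\sigma$ on $G^\alpha$. By Lemma \ref{reallocus}, the equations
\[
S_j(\varrho(B))=C(0)S_{j+1}(B)C(0)^{-1},\qquad j=1,2,
\]
define a holomorphic map $\varrho$ which fixes $B^0$ and preserves $\mathcal R$. Equation \eqref{rotation} says that $B^{-it}$ is the conjugate of $\varrho(B^t)$ by $C(t)C(0)^{-1}\in L$. Differentiating gives
\[
d\varrho(v)\in-iv+[\fl,B^0]\subset-iv+\fq^+ .
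\]
If $v\in\mathcal T$, then $d\varrho(v)\in\mathcal T$, and so $iv\in\mathcal T^-$. Since $\mathcal T$ is a real form, $v=0$. This proves \eqref{transverse}.

The spaces $\mathcal T^-$ and $\fg_4$ have the same real dimension. By \eqref{transverse}, the projection $\mathcal T^-\to\fg_4$ is an isomorphism. By \eqref{Lambda} and \eqref{sl2}, the differential $d\mu$ at $B^0$ vanishes on $\fq^-$ and maps $\fq^+$ onto $\fz^\perp\otimes\C$. It is real on $\mathcal T^+$, so $d\mu(\mathcal T^+)=\fz^\perp$. Therefore the map
\[
\mathcal R\longrightarrow\fz^\perp\times\fg_4,\qquad B\longmapsto(\mathrm{pr}_{\fz^\perp}\,\mu,\;B_4)
\]
is a submersion at $B^0$, and the $\fz$-component of $\mu$ vanishes there to second order. Any local section through $B^0$ has the required properties.
\end{proof}

\section{Hecke modifications of Levi bundles}

\subsection{Turning points}
Choose a general $\lambda\in H^0(\Sigma,K_\Sigma)\otimes_\R\fa$. The canonical system has no base points. Hence each $\alpha(\lambda)$, for $\alpha\in\Delta$, has $2g-2$ simple zeros, and $\alpha(\lambda)$ and $\beta(\lambda)$ have no common zero unless $\beta=\pm\alpha$. For each pair $\pm\alpha$, divide the zeros into two sets $D_\alpha$ and $D_{-\alpha}$ of $g-1$ points each. Let $D$ be the union of all these sets. For $p\in D_\alpha$ we write $\alpha_p=\alpha$, and likewise $e_p$, $e_p^0$, $h_p$, $\fn_p$, $\fz_p$.

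Near $p$ we use a coordinate $z$ such that $z^2=\int_p\alpha_p(\lambda)$. Thus
\begin{equation}\label{primitive}
\int_p\lambda=\tfrac12z^2h_p+\varphi_p(z),
\end{equation}
where $\varphi_p$ takes values in $\ker\alpha_p\otimes\C$, which is central in $\fg^{\alpha_p}$. After multiplying $\lambda$ by a large constant, the discs $U_p=\{|z|<3\}$ are embedded and disjoint.

A \emph{framed} $L$-bundle is a holomorphic $L$-bundle $Q$ with holomorphic trivializations over the $U_p$. Let $\gamma=(\gamma_p)$ be a collection of holomorphic maps $\gamma_p\colon U_p\setminus\{p\}\to G$. Define $E(Q,\gamma)$ by gluing $Q\times_LG$ over $\Sigma\setminus D$ to the trivial bundles over the $U_p$: a section $\phi$, written in the framing, is identified with $\gamma_p\phi$. Multiplying $\gamma_p$ on the left by a holomorphic map $U_p\to G$ does not change the isomorphism class.

For $\xi=(\xi_p)\in\prod_p\fn_p$, we abbreviate $E(Q,(\exp(\xi_p/z)))$ to $E(Q,\xi)$. This class of modifications does not depend on the framing.

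\begin{lemma}\label{reframe}
Let $\xi\in\fn_p$, and let $\ell\colon U_p\to L$ be holomorphic. Then $\exp(\xi/z)\,\ell=\psi\exp(\xi'/z)$, where $\psi\colon U_p\to G$ is holomorphic and $\xi'\in\fn_p$ depends algebraically on $\xi$ and on the $1$-jet of $\ell$ at $p$. If $\xi$ is generic, so is $\xi'$.
\end{lemma}

\begin{proof}
Write $\Ad(\ell^{-1})\xi=\xi_0+z\eta(z)$. Commutators in $\fn_p$ lie in $\fg_{2\alpha_p}$, which is central in $\fn_p$. Therefore
\[
\exp(\xi/z)\,\ell=\ell\exp(\eta)\exp\Bigl(\frac{\xi_0-\frac12[\eta,\xi_0]}{z}\Bigr),
\]
and we can take $\xi'=\xi_0-\frac12[\eta(0),\xi_0]$.
\end{proof}

\subsection{The general bundle}

\begin{proposition}\label{dominance}
There is a dense Zariski open set $\mathcal U$ of stable $G$-bundles with the following property. For $E\in\mathcal U$ and small $\BB$, there is a holomorphic family of isomorphisms
\[
E_\tau\cong E(Q_\tau,\xi_\tau),\qquad\tau\in\BB,
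\]
where the $Q_\tau$ are stable, topologically trivial, framed $L$-bundles, and all components of $\xi_\tau$ are generic.
\end{proposition}

\begin{proof}
Let $\mathcal Y$ be the product of $\prod_p\fn_p$ with the moduli stack of topologically trivial $L$-bundles trivialized over the divisor $2D$. It is smooth and irreducible. By Lemma \ref{reframe}, our construction defines a map from $\mathcal Y$ to the smooth irreducible stack of $G$-bundles. The map is algebraic, because $z$ may be replaced by an algebraic coordinate with the same $2$-jet. It is smooth exactly where its Kodaira--Spencer map is surjective.

We check surjectivity at a suitable point with $\xi=0$. There
\[
H^1(\ad E(Q,0))=H^1(\ad Q)\oplus\bigoplus_{\alpha\in\Delta}H^1(Q(\fn_\alpha)),
\]
where $Q(\fn_\alpha)$ is the associated vector bundle. Variations of $Q$ give the first summand. Variations of the $\xi_p$ with $p\in D_\alpha$ give the cocycles $\dot\xi_p/z$. These span the kernel of
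\[
H^1(Q(\fn_\alpha))\longrightarrow H^1\bigl(Q(\fn_\alpha)\otimes\mathcal O_\Sigma(D_\alpha)\bigr).
\]
Let $Q$ be induced from a general topologically trivial $A_\C$-bundle. Then $Q(\fn_\alpha)$ is a sum of copies of $\mathcal L_\alpha$ and $\mathcal L_\alpha^2$, where $\mathcal L_\alpha$ is a general line bundle of degree zero. As $D_\alpha$ has degree $g-1$, the group on the right vanishes for all $\alpha$.

The smooth locus is therefore a nonempty open subset of $\mathcal Y$. Stability of $Q$ and genericity of $\xi$ are also nonempty open conditions. The intersection of these three open sets has open image. Let $\mathcal U$ be the set of stable bundles in this image. Smoothness allows us to lift the family $E_\tau$ near $\tau=0$.
\end{proof}

From now on we fix $E\in\mathcal U$.

\subsection{Flat metrics away from the turning points}
Put
\[
\mathcal X=\Bigl\{(x_p)\in\bigoplus_{p\in D}\fz_p^\perp\ \Bigm|\ \sum_px_p\in[\fl_\R,\fl_\R]\Bigr\}.
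\]

\begin{lemma}\label{normalform}
After changing the framings of the $Q_\tau$, there are the following data, all continuous in $\tau\in\BB$.
\begin{enumerate}
\item A flat $L_\R$-metric on $Q_\tau$ over $\Sigma\setminus D$, equal to $z^{-h_p/2}L_\R$ on $U_p\setminus\{p\}$. The invariants of its monodromy in $\fl$ are the center of $\fl$.
\item Elements $(x_p)\in\mathcal X$ and $y_p\in\fg_{2\alpha_p}$, and an isomorphism $E_\tau\cong E(Q_\tau,\gamma_\tau)$, where
\begin{equation}\label{target}
\gamma_{\tau,p}=\exp\Bigl(-\frac{2e_p^0+y_p}{4z}\Bigr)\exp(ix_p).
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By Ramanathan's theorem \cite{Ra}, a stable topologically trivial $L$-bundle has a holomorphic connection with monodromy in the maximal compact subgroup $M\exp(i\fa)$, and the invariants of this monodromy in $\fl$ are the center. The connection varies continuously with the bundle.

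Since $D_\alpha$ and $D_{-\alpha}$ have the same cardinality, $\sum_ph_p=0$. So there is a meromorphic $\fa\otimes\C$-valued $1$-form $\nu$ whose poles are simple and lie in $D$, with residues $-h_p/2$. Multiply the parallel frames by $\exp\int\nu$. The monodromy around $p$ becomes $e^{-\pi ih_p}\in L_\R$. The monodromies along standard generators $a_1,b_1,\dots,a_g,b_g$ lie in $MA_\C$. Adding a holomorphic form to $\nu$, we can prescribe the imaginary parts of its $2g$ periods. We choose them so that these monodromies lie in $M\exp(\fa)\subset L_\R$.

The parallel frames now define a flat $L_\R$-metric. Near $p$ it has the form $\ell(z)z^{-h_p/2}L_\R$, with $\ell$ holomorphic on $U_p$. Change the framing by $\ell$. By Lemma \ref{reframe}, we still have $E_\tau\cong E(Q_\tau,\xi)$ with generic $\xi$.

(2) Choose $\ell_p\in L$ such that the $\fg_{\alpha_p}$-component of $\Ad(\ell_p)\xi_p$ is $-e_p^0/2$. We may replace $\exp(\xi_p/z)$ by $\exp(\Ad(\ell_p)\xi_p/z)\,\ell_p$. We claim that there is a decomposition
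\begin{equation}\label{mostow}
\ell_p=\zeta_p\exp(ix_p)\,r_p\,c,
\end{equation}
where $\zeta_p\in L$ fixes $e_p$, $(x_p)\in\mathcal X$, $r_p\in L_\R$, and $c$ is central in $L$ and independent of $p$.

It suffices to treat $M_\C$ and $A_\C$ separately. Mostow's theorem \cite{Mo} states that, for compact connected groups $Z\subset K$, the map
\[
K\times_Z\mathrm{Lie}(Z)^\perp\longrightarrow K_\C/Z_\C,\qquad[r,x]\longmapsto r\exp(ix)Z_\C
\]
is a diffeomorphism. Apply it to the inverses of the $\ell_p$, with $K=M^D$. For $Z$ take the connected subgroup whose Lie algebra is the sum of $\bigoplus_p(\fz_p\cap\fm)$ and the diagonally embedded center of $\fm$. It is compact, and $\mathrm{Lie}(Z)^\perp=\mathcal X\cap\fm^D$. This proves the claim for $M_\C$. For $A_\C$, write $\ell_p=\exp(a_p+ib_p)$ with $a_p,b_p\in\fa$, and put $r_p=\exp a_p$. Then use that $\mathcal X\cap\fa^D$ is the orthogonal complement of the sum of $\bigoplus_p\ker\alpha_p$ and the diagonal.

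Now move $\zeta_p$ to the left, which only changes the $\fg_{2\alpha_p}$-component, and discard it. Absorb $r_p$ in the framing, which preserves (1). Discard $c$, which is an automorphism of $Q_\tau$. What remains is \eqref{target}. Each choice in this proof amounts to a local section of a submersion, so it can be made continuously on a small ball $\BB$.
\end{proof}

We next change the exponents and add a large multiple of $\lambda$.

\begin{lemma}\label{outer}
There is an unbounded set $\mathcal S\subset\R_{>1}$ with the following property. Let $R\in\mathcal S$, and let $\mu=(\mu_p)\in\fl_\R^D$ be small, with
\begin{equation}\label{constraint}
\sum_p\mu_p\in[\fl_\R,\fl_\R].
\end{equation}
Put $\Lambda_p=-\frac12h_p+i\mu_p$. Then there is a framed $L$-bundle $Q_{\tau,\mu,R}$ with a flat $L_\R$-metric over $\Sigma\setminus D$, equal to
\[
z^{\Lambda_p}\exp\Bigl(R\int_p\lambda\Bigr)L_\R
\]
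on $U_p\setminus\{p\}$. These data are continuous in $(\tau,\mu)$, and $Q_{\tau,\mu,R}\to Q_\tau$ uniformly in $\tau$ as $\mu\to0$ and $R\to\infty$. Locally on $\Sigma\setminus D$ the metric is $\Phi\exp(R\int\lambda)L_\R$, where $\Phi$ is holomorphic, and $\Phi$ and $\Phi^{-1}$ are bounded independently of the parameters.
\end{lemma}

\begin{proof}
Consider the groupoid of homotopy classes of paths in $\Sigma\setminus D$ between the points $z=1$ of the discs $U_p$. Let $\rho$ be a homomorphism from this groupoid to $L$ which takes the value $e^{2\pi i\Lambda_p}$ on the loop around $p$. It defines a framed $L$-bundle with a flat connection over $\Sigma\setminus D$, having the parallel frame $z^{\Lambda_p}$ near $p$. The bundle depends continuously on $\rho$ and the $\Lambda_p$. By Lemma \ref{normalform}(1), $Q_\tau$ arises in this way from an $L_\R$-valued homomorphism $\rho_\tau$, with $\mu=0$.

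We first deform $\rho_\tau$ to an $L_\R$-valued homomorphism $\rho_{\tau,\mu}$ with the new local monodromies. Keep its values on a tree joining the base points. We must solve the relation
\[
\prod_j[\rho(a_j),\rho(b_j)]\prod_p\rho(\delta_p)=1,
\]
where $\delta_p$ is the generator going around $p$. By \eqref{constraint}, the second product has changed by an element near $1$ of the connected group with Lie algebra $[\fl_\R,\fl_\R]$. The first product takes values in that group. The image of its differential is the orthogonal complement of the invariants of the $\rho(a_j)$ and $\rho(b_j)$ \cite{Go1}, which is $[\fl_\R,\fl_\R]$. The implicit function theorem gives $\rho_{\tau,\mu}$, continuous in $(\tau,\mu)$, with $\rho_{\tau,0}=\rho_\tau$.

Extend each path $\delta$ of the groupoid radially to the centers of the discs, and put
\[
\chi_R(\delta)=\exp\Bigl(-iR\,\im\int_\delta\lambda\Bigr)\in\exp(i\fa).
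\]
This is a central homomorphism, trivial on the loops around $D$. The groupoid is finitely generated, so $R\mapsto\chi_R$ is a one-parameter subgroup of a compact torus. Choose a sequence $\mathcal S$ tending to infinity along which $\chi_R\to1$.

Define $Q_{\tau,\mu,R}$ by the homomorphism $\rho_{\tau,\mu}\chi_R$, and let $\Phi$ denote its parallel frames. The frames $\Phi\exp(R\int\lambda)$ have holonomy $\rho_{\tau,\mu}(\delta)\exp(R\re\int_\delta\lambda)\in L_\R$. They define the required metric.
\end{proof}

\section{Gluing at the turning points}

\begin{proposition}\label{approx}
For all large $R\in\mathcal S$, there is a continuous family $(\db_{\tau,R},H_{\tau,R})_{\tau\in\BB}$ of holomorphic structures and $G_\R$-metrics on the smooth bundle underlying $E$. As $R\to\infty$, it satisfies, uniformly in $\tau$:
\begin{enumerate}
\item $\|\db_{\tau,R}-\db_\tau\|_{C^0}\to0$;
\item $\|s_H\|_{C^0}\|F_H\|_{C^0}\to0$, where $H=H_{\tau,R}$;
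\item the $L^4$-distance from the Chern connection to a fixed connection tends to infinity.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $x_p$ and $y_p$ be the functions of $\tau$ given by Lemma \ref{normalform}. All estimates below are uniform in $\tau$.

\emph{Step 1: choice of the local models.} At $p$ we use the element $B(x_p',y_p/\sqrt R)$ of Proposition \ref{model}, with $x_p'\in\fz_p^\perp$ still to be chosen. Denote its exponent by $\Lambda_p=-\frac12h_p+i\mu_p$. We need \eqref{constraint} to hold.

The linearization of this condition is the map sending $(x_p')\in\bigoplus_p\fz_p^\perp$ to the central component of $\sum_px_p'$. Its kernel is $\mathcal X$, and it is onto the center of $\fl_\R$. Indeed, a central element orthogonal to its image lies in every $\fz_p$. By \eqref{sl2}, it then commutes with every $\fn_\alpha$, so it is central in $\fg$ and vanishes. By the implicit function theorem, we can satisfy \eqref{constraint}, continuously in $\tau$, with
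\[
x_p'=\frac{2x_p}{\log R}+O\bigl((\log R)^{-2}\bigr).
\]
The same estimate holds for $\mu_p$. Hence
\begin{equation}\label{log}
R^{i\mu_p/2}\longrightarrow\exp(ix_p).
\end{equation}

\emph{Step 2: the metric on the disc.} We drop the subscript $p$ and put $t=R^{h/4}$. With $\varphi$ as in \eqref{primitive}, define holomorphic maps $U_p\to G$ by
\[
\Theta_j(z)=t\,\Psi_j(\sqrt R\,z)\exp(R\varphi(z)).
\]
The Stokes factors are real and commute with $\exp(R\varphi)$. So $H^{\rm in}=\Theta_jG_\R$ does not depend on $j$, and it is a flat metric on the trivial bundle over $U_p$. Since $tR^{\Lambda/2}=R^{i\mu/2}$, we have
\begin{equation}\label{inner}
\Theta_j=tF_j(\sqrt R\,z)t^{-1}\cdot R^{i\mu/2}\cdot z^\Lambda\exp\Bigl(R\int_p\lambda\Bigr).
\end{equation}

\emph{Step 3: the bundle.} Fix a large integer $N$, and put
\[
P(z)=t\exp\Bigl(\sum_{n<N}c_n(\sqrt R\,z)^{-n}\Bigr)t^{-1},\qquad \gamma_{\tau,R}=P\,R^{i\mu/2}.
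\]
In the exponent of $P$, the $\fg_j$-component of $c_n$ is multiplied by $R^{j/4-n/2}z^{-n}$. The power of $R$ is negative except in three cases.
\begin{itemize}
\item For $(j,n)=(4,1)$, the term is $-\sqrt R\,B_4/(4z)=-y/(4z)$.
\item For $(j,n)=(2,1)$, the term is $-B_2/(2z)$, which tends to $-e^0/(2z)$.
\item For $(j,n)=(4,2)$, the term tends to zero. Indeed, $B\to B^0$, and $c_2(B^0)$ lies in the span of $e,h,f$.
\end{itemize}
By \eqref{log}, $\gamma_{\tau,R}$ converges to \eqref{target}, locally uniformly on the punctured disc. Lemma \ref{outer} then gives
\[
E(Q_{\tau,\mu,R},\gamma_{\tau,R})\longrightarrow E(Q_\tau,\gamma_\tau)\cong E_\tau .
\]
As explained in Section \ref{families}, this defines operators $\db_{\tau,R}$ satisfying (1).

\emph{Step 4: interpolation.} Lemma \ref{outer} gives a flat metric $H^{\rm out}$ on our bundle over $\Sigma\setminus D$. Put
\[
Y=R^{i\mu/2}z^\Lambda\exp\Bigl(iR\,\im\int_p\lambda\Bigr).
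\]
The factor $\exp(R\re\int_p\lambda)$ is real. So, in the trivialization over $U_p$, equation \eqref{inner} gives
\begin{equation}\label{compare}
H^{\rm in}=tF_j(\sqrt R\,z)t^{-1}\,Y\,G_\R,\qquad H^{\rm out}=P\,Y\,G_\R .
\end{equation}

In what follows, $C$ denotes exponents which do not depend on $N$. Cover the annulus $1\leq|z|\leq2$ by closed subsectors of $V_0,\dots,V_3$. On each piece, $P^{\pm1}$ and $Y^{\pm1}$ are bounded, and the first two derivatives of $P$ and $Y$ are $O(R^2)$. By Lemma \ref{sectorial}(2) and Cauchy's estimates, the difference $tF_j(\sqrt R\,z)t^{-1}-P$ is $O(R^{C-N/2})$, together with its first two derivatives. Thus the two maps in \eqref{compare} take values in a fixed compact subset of $G/G_\R$. Their derivatives of order at most two are $O(R^C)$, and their $C^2$-distance is $O(R^{C-N/2})$.

Interpolate between them, using a fixed cutoff function and the short geodesics of an auxiliary Riemannian metric on $G/G_\R$. We obtain a global metric $H$, equal to $H^{\rm in}$ on $|z|\leq1$ and to $H^{\rm out}$ outside the discs $|z|<2$. It is flat outside the annuli. On the annuli, comparison with the flat metric $H^{\rm out}$ gives $F_H=O(R^{C-N/2})$.

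The involution $s_H$ is bounded outside the discs $|z|\leq1$, by \eqref{compare} and the last assertion of Lemma \ref{outer}. Inside such a disc, put $w=\sqrt R\,z$. On the $j$-th subsector, $H$ is represented by
\[
t\,\Psi_j(w)\,e^{-\re(w^2)h/2}\exp(iR\,\im\varphi).
\]
This map and its inverse are $O(R^C)$ by Lemma \ref{sectorial}(2). Hence $s_H=O(R^C)$ on $\Sigma$, and (2) holds once $N$ is large enough.

Finally, on a small disc disjoint from the $U_p$, the Chern connection has the parallel frame $\Phi\exp(R\int\lambda)$. Its connection form is therefore $-R\lambda+O(1)$, which gives (3).
\end{proof}

\section{Proofs}

\subsection*{Proof of Theorem \ref{main}}
Let $E\in\mathcal U$, and let $R\in\mathcal S$ be large. Apply Lemma \ref{correction} of the Appendix to the family in Proposition \ref{approx}. We obtain flat connections $\nabla_{\tau,R}$ which preserve $H_{\tau,R}$ and are continuous in $\tau$. They differ from the Chern connections by forms which tend to zero uniformly. In particular, $\nabla_{\tau,R}^{0,1}\to\db_\tau$ in $C^0$, uniformly in $\tau$. By \eqref{kuranishi}, the continuous map
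\[
\tau\longmapsto\tau-\Pi\bigl(\nabla_{\tau,R}^{0,1}\bigr)
\]
sends $\BB$ into itself for large $R$. At a fixed point, $\Pi(\nabla_{\tau,R}^{0,1})=0$. A gauge transformation then carries $\nabla_{\tau,R}$ to a holomorphic connection $\nabla_R$ on $E$, with monodromy in $G_\R$.

These gauge transformations and their inverses are bounded in $W^{1,4}$. By Proposition \ref{approx}(3), the $\nabla_R$ tend to infinity in the affine space of holomorphic connections on $E$. Two connections on $E$ with conjugate monodromy differ by an automorphism of $E$, and the automorphism group is finite. So the $\nabla_R$ give infinitely many conjugacy classes of representations.
\qed

\subsection*{Proof of Corollary \ref{cor1}}
Apply Theorem \ref{main} to $\SU(p,q)\subset\SL(p+q,\C)$. Every $E\in\mathcal U$ has flat Hermitian forms of signature $(p,q)$ with infinitely many different Chern connections. The same is true of $E\otimes\mathcal L$ for every line bundle $\mathcal L$ of degree zero, since $\mathcal L$ is unitary flat. Tensor product defines a finite surjective map from pairs $(E,\mathcal L)$ to stable bundles of degree zero. Hence the bundles so obtained contain a dense Zariski open set.
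\qed

\subsection*{Proof of Theorem \ref{toledo}}
The Toledo invariant is a characteristic number of the underlying topological $G_\R$-bundle, given by a homomorphism $\pi_1(G_\R)\to\R$. In tube type the restricted root system is $C_r$, and the $2r$ long roots give the $r$ factors of a maximal polydisc. With our normalization, the homomorphism takes the value $\pm1$ on the loop $\mathrm{SO}(2)$ in the subgroup $\SL(2,\R)$ of a long root.

Let $D'\subset D$ be the set of the $2r(g-1)$ points at which $\alpha_p$ is long. For each $p\in D'$ choose a sign $\epsilon_p$, and run the construction at $p$ with the triple $(\epsilon_pe_p,h_p,\epsilon_pf_p)$ and the same $\kappa$. The set $\mathcal U$ does not change. Reversing a sign conjugates $B^0$ and its Stokes factors by $u=e^{\pi ih_p/2}$. It also replaces $\ell_p$ by $u\ell_p$ in \eqref{mostow}. Since $u\in\exp(i\fa)$, none of the elements $r_p$ changes. Thus the framed bundles $Q_\tau$, with their flat metrics, can be taken to be the same for all choices of signs.

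We now identify the clutching function of the $G_\R$-bundle defined by $H_{\tau,R}$ around $p$. On the $j$-th part of the annulus, the frame $\Theta_j\exp(-R\re\int_p\lambda)$ of $H^{\rm in}$ is close to the frame $PY$ of $H^{\rm out}$, by \eqref{inner}. The interpolation therefore identifies them up to homotopy. Two consecutive inner frames differ by a conjugate of $S_j$ under $\exp(\fa)$. This conjugate is close to $1$ and lies in the contractible group $N_{\pm\alpha_p}\cap G_\R$. So the clutching function, read in the frames $\Theta_0$ and $PY$, is homotopic to the path from $1$ to $S_1S_2S_3S_4$ which turns on the four unipotent factors successively. For large $R$ we may compute the topological type with $B=B^0$ and with the metric of Lemma \ref{normalform}.

At $B^0$ this is a path in $\SL(2,\R)$ from $1$ to $-1$. It makes an odd number of half turns, and conjugation by $u$ reverses their direction. Hence the Toledo invariant of $\nabla_R$ is
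\[
T_0+\tfrac12\sum_{p\in D'}\epsilon_pm_p,
\]
where the $m_p$ are odd integers, and $T_0$ and the $m_p$ do not depend on $R$ or on the signs. As the signs vary, the extreme values differ by $\sum_p|m_p|\geq2r(g-1)$. By the Milnor--Wood inequality, all values lie in $[-r(g-1),r(g-1)]$. Therefore $|m_p|=1$ for all $p$, and $T_0=0$. Every integer in the interval is thus attained by some choice of signs. For that choice, the proof of Theorem \ref{main} gives infinitely many connections.
\qed

\medskip

The bundles outside $\mathcal U$ remain to be understood. Our method requires a presentation as in Proposition \ref{dominance}, with a stable Levi bundle, and we do not know that a special bundle has one. Does every stable $G$-bundle, or at least every very stable one, admit a holomorphic connection with monodromy in each real form of $G$? Already for $\SU(n,1)$ with $n\geq3$, this would need an understanding of what happens when the Levi bundle becomes unstable.

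\appendix

\section{Two analytic lemmas}

\subsection{Sectorial solutions}

\begin{proof}[Proof of Lemma \ref{sectorial}]
(1) Since $\ad h$ is invertible on $\fq$, successive formal gauge transformations tending to $1$ reduce the coefficient of \eqref{ode} to an $\fl$-valued series $wh+\Lambda/w+O(w^{-2})$. The terms of order $w^0$ and $w^{-1}$ give $[h,c_1]=-B$ and \eqref{Lambda}. The operator $\ad\Lambda$ is small on $\fl$, so $n+\ad\Lambda$ is invertible there for all $n\geq1$. This allows us to remove the terms $O(w^{-2})$. The same two invertibility statements give uniqueness and holomorphic dependence on $B$.

(2) Let $F^{[N]}=\exp(\sum_{n<N}c_nw^{-n})$ with $N$ large, and let $W(w)=w^\Lambda e^{w^2h/2}$. Writing $\Psi=F^{[N]}WZ$ turns \eqref{ode} into
\[
Z'=\bigl(\Ad(W)^{-1}\eta\bigr)Z,\qquad \eta(w)=O(|w|^{1-N}),
\]
where $\eta$ takes values in $\fg^\alpha$. The function $w^2$ maps $V_j$ onto a plane slit along half of the imaginary axis. From each point, follow the vertical half-line in the direction opposite to the slit. On this path $\re w^2$ is constant, so the coefficient of the equation is integrable. The coefficient also tends to zero on distant horizontal segments joining two such paths. There is therefore a unique solution $Z$ which tends to $1$ along all of them. It is $G^\alpha$-valued and holomorphic in $B$.

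Let $w_0$ lie in a closed subsector. On the path from $w_0$ we have $|w|\geq c|w_0|$ for some $c>0$, and $\Ad(W(w_0)W(w)^{-1})$ is $O(|w/w_0|^C)$. Conjugating the equation by the constant $W(w_0)$ and integrating gives
\[
W(w_0)Z(w_0)W(w_0)^{-1}=1+O(|w_0|^{2-N}).
\]
On the central ray of $V_j$, the maps $W^{\pm1}$ grow at most polynomially. Two solutions differ by a constant factor, so for large $N$ this estimate determines $\Psi$ uniquely. Hence $\Psi$ does not depend on $N$, and (2) follows.

(3) On $V_{j-1}\cap V_j$, the matrix $WS_jW^{-1}-1$ decays faster than every power of $w$. There $\re w^2$ is negative for odd $j$ and positive for even $j$. So $S_j-1$ has only positive $h$-weights in the first case, and only negative ones in the second. Finally, uniqueness gives $F_4(e^{2\pi i}w)=F_0(w)$. Thus $\Psi_4=\Psi_0e^{2\pi i\Lambda}$, which is \eqref{relation}.
\end{proof}

\subsection{Correction of an almost flat metric}
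Fix background metrics on $\Sigma$ and on $\ad E$, where $E=(E,\db_0)$ is stable.

\begin{lemma}\label{correction}
There are constants $\varepsilon,C>0$ with the following property. Let $\db$ be a holomorphic structure with $\|\db-\db_0\|_{C^0}<\varepsilon$. Let $H$ be a $G_\R$-metric whose Chern connection $\nabla$ for $\db$ satisfies $\|s_H\|_{C^0}\|F_H\|_{C^0}<\varepsilon$. Then there is a smooth $\ad E$-valued $(1,0)$-form $b$, with $\|b\|_{C^0}\leq C\|F_H\|_{C^0}$, such that
\[
\nabla+b+s_Hb
\]
is flat and preserves $H$. The form $b$ depends continuously, in $C^0$, on $(\db,H)$.
\end{lemma}

\begin{proof}
Here $s_H$ also conjugates the form part, so $b+s_Hb$ is real and the connection preserves $H$. Its curvature is
\[
F_H+[b\wedge s_Hb]+\db b+s_H(\db b).
\]
The first two terms are fixed by $s_H$. So it is enough to solve
\[
\db b=-\tfrac12\bigl(F_H+[b\wedge s_Hb]\bigr).
\]
By Serre duality, $H^1(\ad E\otimes K_\Sigma)=0$. Thus $\db$ maps the $(1,0)$-forms of class $W^{1,4}$ onto the $2$-forms of class $L^4$. For $\db$ near $\db_0$, it has a uniformly bounded right inverse $J$ which is continuous in $\db$. Since $W^{1,4}\subset C^0$, the map
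\[
b\longmapsto-\tfrac12J\bigl(F_H+[b\wedge s_Hb]\bigr)
\]
is a contraction of a ball of radius $C\|F_H\|_{C^0}$ in $C^0$, provided $\varepsilon$ is small. Its fixed point is continuous in the data, and it is smooth by elliptic regularity.
\end{proof}

\end{document}
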